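\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\cyl}{\operatorname{cyl}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\hyp}{\mathrm{hyp}}

\begin{document}

\title{Spectral gap and diameter of random translation surfaces}
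\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32G15, 30F30, 58J50, 60D05}
\keywords{strata of differentials, Masur--Veech measure, large genus, spectral gap}


\begin{abstract}
Mirzakhani proved that a random hyperbolic surface of large genus has a spectral gap and small diameter. We prove counterparts for the Masur--Veech measure, uniformly over all strata of holomorphic differentials. Up to powers of $\log g$, a random translation surface of genus $g$ and area one has first eigenvalue $g$ and diameter $g^{-1/2}$, and its hyperbolic metric has first eigenvalue of order one.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $g\geq 2$ and let $\mu=(m_1,\ldots,m_n)$ be a partition of $2g-2$ into positive integers. The stratum $\HH_1(\mu)$ consists of the compact connected Riemann surfaces of genus $g$ with a holomorphic one-form of area one whose zeros have orders $m_1,\ldots,m_n$. Such a form defines a flat metric with cone angles $2\pi(m_i+1)$, and the result is called a translation surface. By theorems of Masur and Veech, Lebesgue measure in period coordinates induces a finite measure on $\HH_1(\mu)$. We normalize it to a probability measure $\bbP$. If the stratum is disconnected, $\bbP$ is the measure on the whole stratum.

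For $X\in \HH_1(\mu)$, write $\diam(X)$ for the diameter of the flat metric and $\lambda_1(X)$ for the first positive eigenvalue of its (Friedrichs) Laplacian. Thus $\lambda_1(X)$ is the largest number such that
$$\lambda_1(X)\,\min_{c\in\mathbb R}\int_X (f-c)^2\leq \int_X|\nabla f|^2$$
for all Lipschitz functions $f$. Write $\lambda_1^{\hyp}(X)$ for the first positive eigenvalue of the hyperbolic metric on the underlying compact Riemann surface.

A basic problem about any model of random surfaces is to decide how well connected a typical surface of large genus is. Brooks--Makover \cite{BrooksMakover}, for surfaces glued from ideal triangles, and Mirzakhani \cite{Mirzakhani}, for the Weil--Petersson measure, showed that the spectral gap stays bounded below and the diameter is $O(\log g)$. In the second model the gap is now known to tend to $1/4$ \cite{AnantharamanMonk}.

For the Masur--Veech measure the corresponding study was begun by Masur--Rafi--Randecker \cite{MRR}. They bounded the expected covering radius, that is, the largest distance from a point to the set of zeros, by $O(\sqrt{\log g/g})$. This controls the diameter when there are few zeros, but in the principal stratum it gives only $O(\sqrt{g\log g})$. Later work describes the short saddle connections \cite{MRR2} and the local limit \cite{BRV}. These results are local, and they do not exclude a bottleneck between two halves of the surface. To our knowledge it has remained open whether the diameter tends to zero in the principal stratum, and whether $\lambda_1$ tends to infinity along any sequence of strata. We answer both questions, and determine the rates up to logarithmic factors.

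\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ with the following property. For every $g\geq 2$, every $\mu$ and every $1\leq t\leq g^5$, a random surface $X\in\HH_1(\mu)$ satisfies
\begin{eqnarray}
\label{eq:flat}
\lambda_1(X) & \geq & \frac{g}{C\,(t^2+\log g)\log^2 g},\\
\label{eq:hyp}
\lambda_1^{\hyp}(X) & \geq & \frac{1}{C\,(t^2+\log g)^2\log^2 g},\\
\label{eq:diam}
\diam(X) & \leq & \frac{C\,t\log^2 g}{\sqrt g}
\end{eqnarray}
with probability at least $1-C/t^2$.
\end{theorem}

In particular, taking $t^2=\log g$, we get $\lambda_1\geq g/(2C\log^3 g)$ and $\lambda_1^{\hyp}\geq 1/(4C\log^4 g)$ with probability tending to one.

\begin{corollary}
\label{cor:diam}
The expected diameter of a surface in $\HH_1(\mu)$ is $O(g^{-1/2}\log^2 g)$, uniformly in $\mu$.
\end{corollary}

Both statements are proved in Section~\ref{sec:proof}. Section~\ref{sec:example} shows that the powers of $g$ cannot be improved (Corollary~\ref{cor:exponents}) and that \eqref{eq:flat} fails on hyperelliptic components. We do not determine the correct powers of $\log g$.

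As in \cite{Mirzakhani}, and as in the work of Budzinski--Chapuy--Louf on triangulations of high genus \cite{BCL}, we bound the probability of a bottleneck by cutting along it and counting the two sides. The difficulty here is that the sides have polygonal boundary with many shared periods, whereas the volume estimates at our disposal concern closed surfaces. We therefore replace a stratum by its square-tiled surfaces with polynomially many squares, and close up each side by adding one triangle for each boundary edge. A cut with $k$ edges then costs a factor $g^{O(k)}$. The volume asymptotics of Aggarwal \cite{AggarwalVol} and Chen--M\"oller--Sauvaget--Zagier \cite{CMSZ} provide a gain that is exponential in the size of the smaller side.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $C$ and $c$ denote positive absolute constants that may change from line to line, and $\asymp$ means equality up to such constants.

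\subsection{Volumes and short geodesics}
\label{subsec:known}

We index strata by cone angles and allow marked points. For a partition $\ba=(a_1,\ldots,a_n)$ of $N=|\ba|$, let $\HH[\ba]$ be the space of connected translation surfaces $X$ of arbitrary area with an unordered set $\Sigma$ of $n$ points of angles $2\pi a_1,\ldots,2\pi a_n$, and no cone points outside $\Sigma$. When it is nonempty, $N=2g-2+n$ and its complex dimension is $N+1$. Let $\nu$ be Lebesgue measure on this orbifold, normalized by the lattice $H^1(X,\Sigma;\bbZ[i])$.

If $\ba$ has $r_j$ parts equal to $j$, set $z(\ba)=\prod_j j^{r_j}r_j!$. Deleting one part divides $z(\ba)$ by a number between $1$ and $N$.

With labelled zeros, the Masur--Veech volume of the stratum is
$$2(N+1)\,\nu\{\area\leq 1\}\prod_j r_j!.$$
When all $a_i\geq 2$, this volume equals $(4+O(1/g))/\prod_i a_i$, and the area Siegel--Veech constant is $c_{\rm area}=1/2+O(1/g)$. Both estimates are uniform in $\ba$; see \cite[Theorem 1.5]{CMSZ} and \cite{AggarwalVol, AggarwalSV}. Neither quantity changes when a marked point is added, and each genus has finitely many strata without marked points. Hence for all nonempty $\HH[\ba]$, including those of genus one,
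\begin{eqnarray}
\label{eq:volume}
\nu\{\area\leq A\}\asymp \frac{A^{N+1}}{N\,z(\ba)} \qquad \mbox{and}\qquad c_{\rm area}\leq C.
\end{eqnarray}

Let $\sys(X)$ be the length of the shortest saddle connection, and $\cyl(X)$ the length of the shortest closed geodesic avoiding $\Sigma$. Every essential loop has length at least $\sys(X)$.

\begin{lemma}
\label{lem:thin}
A random surface of area one in $\HH[\ba]$ satisfies
$$\bbP(\cyl\leq \ell)\leq CN\ell^2\qquad\mbox{and}\qquad \bbP(\sys\leq \ell)\leq CN^6\ell^2.$$
\end{lemma}

Estimates of this kind appear in \cite{MRR}. We only need a polynomial dependence on $N$ in the second one, which has a short proof.

\begin{proof}
By the Siegel--Veech formula \cite{Veech, EskinMasur}, the expected numbers of maximal cylinders of circumference at most $\ell$ and of saddle connections of length at most $\ell$ are $\pi c_{\rm cyl}\ell^2$ and $\pi c_{\rm sc}\ell^2$, for constants depending on $\ba$. Vorobets \cite{Vorobets} showed that $c_{\rm cyl}=Nc_{\rm area}$, which gives the first bound.

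For the second, use the measure $e^{-\area}\nu$, whose total mass is $Z(\ba)\asymp N!/z(\ba)$. For $\ell=1$ the integrals of the two counting functions are $\pi c_{\rm area}Z(\ba)$ and $\pi c_{\rm sc}Z(\ba)/N$.

Cut a surface along a saddle connection $\gamma$ and insert a cylinder of circumference $|\gamma|$, with arbitrary height $h$ and twist. This adds one period coordinate, whose total weight is $\int_0^\infty |\gamma|e^{-|\gamma|h}dh=1$. The new surface together with the cylinder determines the old surface together with $\gamma$. The new partition $\ba'$ has size $N+1$, and arises by merging two parts or splitting one. There are at most $CN^2$ such partitions, and each has $Z(\ba')\leq CN^3Z(\ba)$. Therefore
$$c_{\rm sc}Z(\ba)/N\leq \sum_{\ba'}c_{\rm area}(\ba')Z(\ba')\leq CN^5Z(\ba). \qedhere$$
\end{proof}

We also record that every $x\in X$ satisfies
\begin{eqnarray}
\label{eq:radius}
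d(x,\Sigma)\leq \max\big\{2\sqrt{\area(X)},\ \area(X)/\cyl(X)\big\}.
\end{eqnarray}
Indeed, let $r=d(x,\Sigma)$. Either the disc of radius $r/2$ about $x$ is embedded, or $x$ lies on a closed geodesic of length less than $r$. In the second case the maximal cylinder around this geodesic has height at least $r$.

\subsection{Square-tiled surfaces of polynomial size}
\label{subsec:lattice}

Fix a large number $L$ and put $\eta=L^{-20}$. A surface in $\HH[\ba]$ is \emph{$L$-bounded} if $N\leq L$, $\area\leq L$ and $\sys\geq 1/L$. It is \emph{integral} if all its relative periods lie in $\eta\bbZ[i]$. Two surfaces are \emph{close} if there is a $(1+1/L)$-bi-Lipschitz homeomorphism between them that respects $\Sigma$. It is important that the following comparison loses no factor exponential in $N$.

\begin{lemma}
\label{lem:lattice}
{\rm (i)} The number of $L$-bounded integral surfaces in $\HH[\ba]$ of area at most $A$ is at most $CL\,\eta^{-2N-2}\,\nu\{\area\leq A\}$.

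{\rm (ii)} If $E\subset\HH[\ba]$ is a measurable set of $L$-bounded surfaces, then at least $c\,\eta^{-2N-2}\,\nu(E)$ integral surfaces are close to a member of $E$.
\end{lemma}

\begin{proof}
For $v\in H^1(X,\Sigma;\bbC)$, let $\|v\|_X$ be the supremum of $|v(\gamma)|/{\rm length}(\gamma)$ over nonconstant paths $\gamma$ with endpoints in $\Sigma$. This is the norm of \cite{AGY}. A homeomorphism exhibiting two surfaces as close changes it by a factor of at most $1+1/L$. Put $r=L^{-8}$, and let $b(X)$ be the Lebesgue measure of the ball $\{\|v\|_X\leq r\}$. Since the real dimension is at most $2L+2$, close surfaces have comparable values of $b$.

Let $X$ be $L$-bounded and take a Delaunay triangulation with vertex set $\Sigma$ \cite{MasurSmillie}. By \eqref{eq:radius} its circumradii are at most $L^2$. So its edges have length at most $2L^2$, and its triangles have heights at least $L^{-4}/2$. If $|v|\leq\theta$ on every edge, the piecewise constant one-form representing $v$ has norm at most $4L^4\theta$. This has two consequences.

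First, if $\|v\|_X\leq r$, we may take $\theta=2L^2r$. Adding $v$ to the edge vectors then produces a surface $X+v$ close to $X$.

Second, the edges not crossed by a spanning tree of the dual graph form a basis of $H_1(X,\Sigma;\bbZ)$, in which every edge has coefficients $0,\pm1$. Hence $H^1(X,\Sigma;\eta\bbZ[i])$ has a fundamental domain on which $\|\cdot\|_X\leq 8L^5\eta\leq r/(2L)$. It follows that, both on $X$ and on any surface close to it, a ball of radius $r$ or $(1+1/L)r$ contains $\asymp\eta^{-2N-2}b(X)$ points of any translate of this lattice.

In general, write $X+v$ for the endpoint of the straight path in period coordinates, when that path exists. For any measurable $F\geq 0$ on such pairs $(X,v)$, reversing the path gives
\begin{eqnarray}
\label{eq:transport}
\int \sum_{v:\, X+v\ {\rm integral}}F(X,v)\,d\nu(X)=\sum_{Y\ {\rm integral}}\frac{1}{|\Aut Y|}\int F(Y+u,-u)\,du.
\end{eqnarray}
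Here $1\leq|\Aut Y|\leq N$, because translation automorphisms act freely on the $N$ rightward directions at $\Sigma$.

For (ii), let $F(X,v)=1/b(X)$ if $X\in E$ and $\|v\|_X\leq r$, and let $F=0$ otherwise. The left side of \eqref{eq:transport} is at least $c\,\eta^{-2N-2}\nu(E)$. On the right only surfaces $Y$ close to a member of $E$ contribute. Each contributes at most $C$, since $\|u\|_Y\leq (1+1/L)r$ and $b(Y+u)\asymp b(Y)$ on the support.

For (i), let $F(X,v)=1/b(X)$ if $Y=X+v$ is one of the surfaces to be counted and $\|v\|_Y\leq r$, and let $F=0$ otherwise. Each such $Y$ contributes at least $c/L$ on the right. On the left the inner sum is at most $C\eta^{-2N-2}$, and it vanishes unless $\area(X)\leq (1+1/L)^2A$. This set has measure at most $C\nu\{\area\leq A\}$.
\end{proof}

\section{Expansion of random translation surfaces}
\label{sec:proof}

Fix $\mu$ and let $a_i=m_i+1\geq 2$, so that $g\leq N\leq 4g$. We may assume that $N$ is large, because for bounded $g$ Theorem~\ref{thm:main} is vacuous once $C$ is large. Set
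$$s=1/t,\qquad \eps=N^{-10},\qquad L=N^{12},\qquad \eta=L^{-20}.$$
On a surface $Y\in\HH[\ba]$ consider the $1$-Lipschitz function
$$\delta(y)=\min\big\{s,\ \max\{\eps,\ d(y,\Sigma)\}\big\}.$$
We call $Y$ \emph{admissible} if it is integral, $\area(Y)\leq N+1$, $\sys(Y)\geq\eps$, and every essential loop through a point $y$ has length at least $\delta(y)$.

\subsection{A triangulation with bounded angles}

An admissible surface $Y$ is tiled by squares of side $\eta$, with $\Sigma$ among their corners. Choose a maximal set $\VV\supset\Sigma$ of corners such that
$$d(v,v')\geq \tfrac1{100}\max\{\delta(v),\delta(v')\}\quad\mbox{for distinct } v,v'\in\VV.$$
By maximality every corner $y$ lies within $\delta(y)/99$ of $\VV$. Hence every point $x$ lies within $\delta(x)/90$ of $\VV$. Fix a Delaunay triangulation with vertex set $\VV$.

A triangle with circumcenter $x$ has circumradius at most $\delta(x)/90$. None of its sides is a loop, since such a loop would be essential and too short. So its sides have length at least $\delta(x)/102$, and its angles have sine at least $0.4$. We obtain the following properties.
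\begin{itemize}
\item The angles are bounded away from zero. Each triangle has diameter $\asymp\delta$ and area $\asymp\delta^2$, where $\delta$ is evaluated at any of its points.
\item All edge vectors lie in $\eta\bbZ[i]$ and have length between $\eps/102$ and $1$. All heights are at least $\eps/300$.
\item A triangle with a vertex in $\Sigma$ has diameter at most $\eps/44$. On an edge or a triangle with no vertex in $\Sigma$ we have $d(\cdot,\Sigma)\geq \eps/300$, and hence $d(\cdot,\Sigma)\geq\delta/300$.
\end{itemize}

For a set $R$ of triangles, let $|R|$ be its cardinality, $A(R)$ its area, and $2\pi\Theta(R)$ the sum of its angles at points of $\Sigma$. Let $k(R)$ be the number of edges that separate $R$ from its complement $R^c$. Define the weight
$$w(R)=A(R)+\Theta(R).$$
The total weight is $W=\area(Y)+N\leq 2N+1$.

\begin{lemma}
\label{lem:count}
We have $|R|\leq C\big(t^2A(R)+(\Theta(R)+k(R))\log N\big)$.
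\end{lemma}

\begin{proof}
We have $|R|\leq C\int_R\delta^{-2}$. The points at distance at least $s$ from $\Sigma$ contribute at most $t^2A(R)$ to the integral.

Every other point of $R$ is the end of a shortest segment from $\Sigma$. Up to a null set, such a segment either starts inside $R$, or crosses a separating edge $e$ transversally. The initial directions of the first kind have total measure $2\pi\Theta(R)$.

In the second case $e$ has no endpoint in $\Sigma$, since otherwise the shortest segment to a point of $e$ runs along $e$. Moreover each point $y\in e$ is crossed by shortest segments of at most one initial direction, since two of them would allow a shortcut. So the directions associated with $e$ have measure at most $\int_e|dy|/d(y,\Sigma)\leq C$.

In polar coordinates each direction contributes at most
$$\int_0^s \frac{r\,dr}{\max\{\eps,r\}^2}\leq C\log N,$$
and the lemma follows.
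\end{proof}

\subsection{An isoperimetric inequality}

Let $K$ be a large absolute constant. We say that an admissible surface is \emph{expanding} if
\begin{eqnarray}
\label{eq:iso}
w(R)\leq K\,k(R)\log N\qquad\mbox{whenever } w(R)\leq W/2.
\end{eqnarray}

\begin{proposition}
\label{prop:iso}
If $K$ is large enough, the number of admissible surfaces that are not expanding is at most $N^{-20}M$, where $M=\eta^{-2N-2}\,\nu\{\area\leq N\}$.
\end{proposition}

\begin{proof}
In this proof the constants $C$ do not depend on $K$.

\emph{Reduction to connected sides.} Suppose that \eqref{eq:iso} holds whenever $R$ and $R^c$ are both connected in the dual graph. Let $R$ be connected with $w(R)\leq W/2$. The components $S_j$ of $R^c$ have connected complements, and $k(R)=\sum_j k(S_j)$. If some $w(S_j)>W/2$, apply \eqref{eq:iso} to $S_j^c\supset R$. Otherwise apply it to each $S_j$ and use $w(R)\leq\sum_j w(S_j)$. In both cases \eqref{eq:iso} holds for $R$. Summing over components, it holds for all $R$ of weight at most $W/2$.

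So a surface $Y$ that is not expanding is divided by some number $k\geq1$ of edges into connected sets $R_1,R_2$, each of weight more than $Kk\log N$. In particular $7k\leq N$.

\emph{Closing up the sides.} Cut $Y$ along these edges. The oriented boundary edges of $R_1$ have holonomies $h_1,\ldots,h_k$ of length at most $1$, and their sum is zero. By the Steinitz lemma \cite{GS}, such vectors in the plane can be ordered so that all partial sums $\sigma_j=h_1+\cdots+h_j$ satisfy $|\sigma_j|\leq 2$. Put $\sigma_0=\sigma_k=0$.

By comparing areas, we find $\zeta\in\eta\bbZ[i]$ with $|\zeta|\leq1$ at distance at least $1/(10k)$ from each line through $\sigma_{j-1}$ and $\sigma_j$. The three vectors
$$-h_j,\qquad \zeta-\sigma_{j-1},\qquad \sigma_j-\zeta$$
are not collinear and have sum zero. Hence, in one of their two cyclic orders, they are the oriented sides of a positively oriented triangle $\Delta_j$. Glue the side $-h_j$ of $\Delta_j$ to the edge $h_j$ of $R_1$. Glue the side $\sigma_j-\zeta$ of $\Delta_j$ to the side $\zeta-\sigma_j$ of $\Delta_{j+1}$, with indices modulo $k$. Every gluing is a translation that matches opposite vectors, so we obtain a closed connected translation surface $Y_1$.

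We mark on $Y_1$ the zeros of $Y$ interior to $R_1$ and the vertices of the $\Delta_j$. All other points are regular. Let $\bb_1$ and $\bc_1$ be the partitions recording the angles at these two kinds of points, and put
$$N_1=|\bb_1|+|\bc_1|,\qquad A_1=\lceil\area(Y_1)\rceil.$$
Define $Y_2,\bb_2,\bc_2,N_2,A_2$ in the same way. Write $\ba=\bb_0\cup\bb_1\cup\bb_2$, where $\bb_0$ records the zeros on the cut.

The cut has at most $k$ vertices, and each $\Delta_j$ has area at most $2$. Therefore $\bb_0$ has at most $k$ parts, each $\bc_i$ has at most $3k$ parts, and
\begin{eqnarray}
\label{eq:sizes}
N_1+N_2\leq N+2k,\qquad A_1+A_2\leq N+7k,\qquad |\bc_1|+|\bc_2|\geq|\bb_0|.
\end{eqnarray}
All triangles of $Y_i$ have heights at least $c\,\eps/k\geq 1/L$. So $Y_i$ is $L$-bounded, and it is integral by construction. Number the sides so that $x=A_1/(A_1+A_2)\leq 1/2$. Then
\begin{eqnarray}
\label{eq:large}
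A_1+N_1\geq w(R_1)>Kk\log N\qquad\mbox{and}\qquad xN\geq A_1/2.
\end{eqnarray}

\emph{Counting.} The $k$ edges of the cut appear as saddle connections on both $Y_1$ and $Y_2$. Listing them in matching order, with their orientations, allows us to recover $Y$. Each is specified by its holonomy, for which there are at most $9\eta^{-2}$ choices, and by one of at most $2N$ outgoing directions with that slope and sense. So each pair $(Y_1,Y_2)$ arises from at most $N^{Ck}$ surfaces $Y$.

Fix $k$, the $A_i$ and all the partitions. By Lemma~\ref{lem:lattice}(i) and \eqref{eq:volume}, there are at most $CL\,\eta^{-2N_i-2}A_i^{N_i+1}/z(\bb_i)$ possibilities for $Y_i$. By \eqref{eq:sizes},
$$\eta^{-2N_1-2N_2-4}(A_1+A_2)^{N_1+N_2+2}\leq N^{Ck}\,\eta^{-2N-2}N^N,$$
while $M\asymp\eta^{-2N-2}N^N/z(\ba)$. Hence the number of surfaces $Y$ with these data is at most
\begin{eqnarray}
\label{eq:term}
N^{Ck}\,M\,\frac{z(\ba)}{z(\bb_1)z(\bb_2)}\,x^{N_1}(1-x)^{N_2}.
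\end{eqnarray}
The fraction equals $z(\bb_0)\leq N^k$ times the number of decompositions $\{1,\ldots,n\}=I_0\sqcup I_1\sqcup I_2$ that induce $\bb_0,\bb_1,\bb_2$. So we may sum over such decompositions in place of the $\bb_i$.

Put $p=\sqrt2\,x$, $q=1-x$ and $\rho=(1-x/2)^{1/2}$. Since $x\leq1/2$, we have $p^2+q^2\leq\rho^2$. Thus $p,q\leq\rho<1$, and $p^a+q^a\leq\rho^a$ for every $a\geq2$. By \eqref{eq:sizes} and \eqref{eq:large},
\begin{eqnarray*}
x^{N_1}(1-x)^{N_2}&=&2^{-N_1/2}\,p^{N_1}q^{N_2}\\
&\leq& e^{A_1/8}N^{-Kk/8}\prod_{i\in I_0}\rho^{a_i}\prod_{i\in I_1}p^{a_i}\prod_{i\in I_2}q^{a_i}.
\end{eqnarray*}
For fixed $I_0$, the sum of the triple product over all $(I_1,I_2)$ is
$$\prod_{i\in I_0}\rho^{a_i}\prod_{i\notin I_0}(p^{a_i}+q^{a_i})\leq\rho^N\leq e^{-xN/4}\leq e^{-A_1/8}.$$
There are at most $N^{Ck}$ choices of $I_0,\bc_1,\bc_2,A_1,A_2$. So the sum of \eqref{eq:term} over all data is at most $M\sum_{k\geq1}N^{(C-K/8)k}$. This is at most $N^{-20}M$ for large $K$.
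\end{proof}

\subsection{Eigenvalues and diameter}

We now fix $K$ as in Proposition~\ref{prop:iso}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first establish three estimates on an expanding surface $Y$, and then transfer them to a random surface. By \eqref{eq:iso} and Lemma~\ref{lem:count}, every $R$ with $w(R)\leq W/2$ satisfies
\begin{eqnarray}
\label{eq:two}
A(R)\leq\alpha\,k(R)\qquad\mbox{and}\qquad |R|\leq\beta\,k(R),
\end{eqnarray}
where $\alpha=K\log N$ and $\beta=C(t^2+\log N)\log N$.

\emph{Poincar\'e inequalities.} We run the usual proof of the discrete Cheeger inequality with the two measures in \eqref{eq:two}. Let $f$ be a Lipschitz function on $Y$, and let $f_T$ be its mean on a triangle $T$. The angles are bounded below and the triangles have diameter at most $1$. So the Poincar\'e and trace inequalities on a triangle give
\begin{eqnarray}
\label{eq:local}
\sum_T\int_T(f-f_T)^2+\sum_{T\sim T'}(f_T-f_{T'})^2\leq C\int_Y|\nabla f|^2,
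\end{eqnarray}
where the second sum runs over the edges of the dual graph.

Subtract a constant from $f$ so that $\{T: f_T>0\}$ and $\{T: f_T<0\}$ both have weight at most $W/2$. Let $\phi$ be the positive or the negative part of $T\mapsto f_T$, and put
$$S=\sum_{T\sim T'}|\phi_T^2-\phi_{T'}^2|,\qquad D=\sum_{T\sim T'}(\phi_T-\phi_{T'})^2.$$
Integrating \eqref{eq:two} over the superlevel sets of $\phi^2$ gives $\sum_T A(T)\phi_T^2\leq\alpha S$ and $\sum_T\phi_T^2\leq\beta S$. The dual graph is trivalent, so the Cauchy--Schwarz inequality gives $S^2\leq 6D\sum_T\phi_T^2\leq 6\beta DS$. Thus $S\leq6\beta D$, and by \eqref{eq:local}
\begin{eqnarray}
\label{eq:discrete}
\sum_TA(T)f_T^2\leq C\alpha\beta\int_Y|\nabla f|^2,\qquad \sum_Tf_T^2\leq C\beta^2\int_Y|\nabla f|^2.
\end{eqnarray}

Write $r=d(\cdot,\Sigma)$ and consider the density
$$\omega=\frac{1}{r\log(e+\eps/r)}.$$
Every triangle satisfies
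$$\int_T\omega^2\leq C\qquad\mbox{and}\qquad\int_T(f-f_T)^2\omega^2\leq C\int_T|\nabla f|^2.$$
If $T$ has no vertex in $\Sigma$, this follows from $\omega\leq300/\delta$. Otherwise rescale $T$ to unit size, with its vertex in $\Sigma$ at the origin, and extend $f-f_T$ to a function of comparable $H^1$ norm supported in a disc of bounded radius. The second bound is then a case of the classical Hardy--Leray inequality, which for the unit disc $\mathbb D$ reads
$$\int_{\mathbb D} \frac{u^2}{|y|^2\log^2|y|}\leq4\int_{\mathbb D}|\nabla u|^2\qquad\mbox{for } u\in H^1_0(\mathbb D).$$
The first bound is a direct computation. Together with \eqref{eq:local} and \eqref{eq:discrete}, we obtain for every Lipschitz $f$
\begin{eqnarray}
\label{eq:poincare}
\begin{aligned}
\min_{b\in\mathbb R}\int_Y(f-b)^2&\leq C\alpha\beta\int_Y|\nabla f|^2,\\
\min_{b\in\mathbb R}\int_Y(f-b)^2\omega^2&\leq C\beta^2\int_Y|\nabla f|^2.
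\end{aligned}
\end{eqnarray}

\emph{Growth of balls.} Fix $o\in Y$, and let $B_u$ be the set of triangles at distance at most $u$ from $o$. For adjacent triangles we have $|d(o,T)-d(o,T')|\leq C\diam (T)$. Let $U$ be the union of the triangles with $d(o,T)\in[u-1,u+2]$. Then
$$\int_u^{u+1}k(B_v)\,dv\leq C\sum_{T\subset U}\diam (T)\leq C\int_U\delta^{-1}\leq C\,t\,w(B_{u+4}\setminus B_{u-4}).$$
To see the last step, note that the points with $r\geq s$ contribute at most $t\area(U)$. Every other point of $U$ has a nearest zero, all of whose triangles lie in $B_{u+4}\setminus B_{u-4}$. In polar coordinates each direction at such a zero contributes at most $1$.

As long as $w(B_{u+4})\leq W/2$, the left side is at least $w(B_{u-4})/\alpha$ by \eqref{eq:iso}. Hence
$$w(B_{u+4})\geq\Big(1+\frac{c}{t\log N}\Big)\,w(B_{u-4}).$$
Since $w(B_0)\geq c\,\eps^2$, we get $w(B_u)>W/2$ for some $u\leq Ct\log^2N$. Any two sets of weight more than $W/2$ share a triangle. Therefore
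\begin{eqnarray}
\label{eq:diamY}
\diam(Y)\leq Ct\log^2N.
\end{eqnarray}

\emph{Transfer to random surfaces.} By Lemma~\ref{lem:thin}, outside a set of probability $C(N^{-15}+t^{-2})$ a surface in $\HH_1(\mu)$ has $\sys\geq3\eps/\sqrt N$ and $\cyl\geq3s/\sqrt N$. Let $X$ be a dilation of such a surface with area in $[N/2,N]$. Then $X$ is $L$-bounded, $\sys(X)\geq2\eps$ and $\cyl(X)\geq2s$.

A shortest essential loop through $x\in X$ either meets $\Sigma$, or is a closed geodesic avoiding $\Sigma$. So its length is at least $\min\{2d(x,\Sigma),2s\}$. It is also at least $2\eps$, and hence at least $2\delta(x)$. It follows that every integral surface close to $X$ is admissible.

The estimates \eqref{eq:poincare} and \eqref{eq:diamY} pass to close surfaces at the cost of a constant factor. Let $E$ be the set of surfaces $X$ as above that violate one of them with the enlarged constant. No integral surface close to a member of $E$ is expanding. By Lemma~\ref{lem:lattice}(ii) and Proposition~\ref{prop:iso},
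$$\nu(E)\leq CN^{-20}\,\nu\{\area\leq N\}\leq CN^{-20}\,\nu\{N/2\leq \area\leq N\}.$$
Recall that $t\leq N^5$. We conclude that, with probability at least $1-C/t^2$, a surface in $\HH_1(\mu)$ has a dilation $X$ of area in $[N/2,N]$ that satisfies \eqref{eq:poincare}, \eqref{eq:diamY} and $\sys(X)\geq2\eps$. Scaling back to area one gives \eqref{eq:flat} and \eqref{eq:diam}.

Finally, let $\omega_{\hyp}$ be the length density of the hyperbolic metric with respect to the flat metric of $X$. The Schwarz--Pick lemma, applied to immersed Euclidean discs, gives $\omega_{\hyp}\leq2/r$. Around a zero of angle $2\pi a$, the ball of radius $\eps$ is conformally the unit disc with a coordinate $\xi$ such that $r=\eps|\xi|^a$. There the same lemma gives
$$\omega_{\hyp}\leq\frac{1}{a\,r\sinh\big(a^{-1}\log(\eps/r)\big)}\leq\frac1{r\log(\eps/r)}.$$
Using this for $r\leq\eps/2$ and the first bound elsewhere, we get $\omega_{\hyp}\leq C\omega$. The Dirichlet integral is conformally invariant, so the second inequality in \eqref{eq:poincare} yields $\lambda_1^{\hyp}\geq c/\beta^2$. This is \eqref{eq:hyp}.
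\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:diam}]
We integrate $\bbP(\diam>u)$ over $u>0$. By \eqref{eq:diam}, the range $u\leq g^4$ contributes $O(g^{-1/2}\log^2g)$.

By \eqref{eq:radius}, a surface of area one is covered by fewer than $2g$ balls of radius $\max\{2,1/\cyl\}$. Since it is connected, $\diam\leq 4g\max\{2,1/\cyl\}$. For $u> g^4\geq 8g$, Lemma~\ref{lem:thin} therefore gives $\bbP(\diam>u)\leq Cg^3/u^2$. This range contributes $O(1/g)$.
\end{proof}

\section{Special families of surfaces}
\label{sec:example}

We first recall bounds in the opposite direction that hold for every $X\in\HH_1(\mu)$. By the inequality of Yang--Yau \cite{YangYau}, a surface of area one with a holomorphic map of degree $d$ to the sphere has $\lambda_1\leq8\pi d$. Its proof applies unchanged to metrics with cone points, so $\lambda_1(X)\leq8\pi(g+1)$. By Cheng \cite{Cheng}, $\lambda_1^{\hyp}(X)\leq1/4+o(1)$ as $g\to\infty$. Finally, the $r$-neighborhood of the zeros has area at most $\pi Nr^2$, so $\diam(X)\geq(4\pi g)^{-1/2}$.

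The next two examples show that an exceptional set is needed in Theorem~\ref{thm:main}.

\begin{example}
\label{ex:cylinder}
Suppose that $X$ contains a cylinder of height $h$, and let $y\in[0,h]$ be the height function on it. The function $\sin(2\pi y/h)$, extended by zero, has mean zero. Hence $\lambda_1(X)\leq4\pi^2/h^2$, and clearly $\diam(X)\geq h/2$. The action of ${\rm SL}_2(\mathbb R)$ makes $h$ arbitrarily large. So in every stratum $\lambda_1$ is arbitrarily small, and the diameter arbitrarily large, on sets of positive measure.
\end{example}

\begin{example}
\label{ex:hyp}
Every surface in a hyperelliptic component of $\HH_1(2g-2)$ or $\HH_1(g-1,g-1)$ is a double cover of the sphere, so it has $\lambda_1\leq16\pi$. For large $g$ and $t^2=\log g$, such a component therefore lies entirely in the exceptional set. Thus the measure on the whole stratum cannot be replaced by the measure on an arbitrary component. Theorem~\ref{thm:main} does hold for any component that carries a fixed positive proportion of the volume.
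\end{example}

Theorem~\ref{thm:main} with $t^2=\log g$, together with the bounds at the beginning of this section, determines all three exponents.

\begin{corollary}
\label{cor:exponents}
For any sequence of strata with $g\to\infty$, the following limits hold in probability:
$$\frac{\log\lambda_1(X)}{\log g}\to1,\qquad\frac{\log\lambda_1^{\hyp}(X)}{\log g}\to0,\qquad\frac{\log\diam(X)}{\log g}\to-\frac12.$$
\end{corollary}

\begin{remark}
The factor $\log N$ in \eqref{eq:iso} comes from the polynomial cost of each edge of the cut, and our argument does not remove it. In particular, we do not decide whether $\lambda_1^{\hyp}$ stays bounded away from zero in probability, as it does for the Weil--Petersson measure.
\end{remark}

\end{document}
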